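# The sharp rate for the corank of dense random regular digraphs and Bernoulli matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be the adjacency matrix of a uniformly random $d$-regular digraph on $n$ vertices, with $\lambda n\le d\le(1-\lambda)n$. We prove that
$$\mathbb P[\operatorname{rank}A\le n-k]=\binom nd^{-(1+o(1))k}$$
uniformly over all $k\ge1$ for which the event is nonempty. The case $k=1$ determines the exponential rate of the singularity probability. The same proof shows that a random sign matrix has corank at least $k$ with probability $(1/2+o(1))^{nk}$ for all $1\le k<n$, as conjectured by Hunter, Kwan, Sauermann and Sawhney.

## 1. Introduction

Let $\mathcal M_{n,d}$ be the set of $n\times n$ zero-one matrices with all row and column sums equal to $d$. Ranks are over $\mathbb R$. We fix $0<\lambda\le1/2$.

### Previous results

Let $A$ be uniform on $\mathcal M_{n,d}$, with $\lambda n\le d\le(1-\lambda)n$. Jain, Sah and Sawhney [JSS1] proved Cook's conjecture that $A$ is singular with probability at most $2e^{-c_\lambda n}$. Liang, Yu and Yu [LYY] extended this to
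$$\mathbb P[\operatorname{rank}A\le n-k]\le2e^{-c_\lambda nk}\qquad(1\le k\le n).$$
In both results $c_\lambda>0$ is unspecified. To our knowledge, the correct exponent was not known for any $k$.

For independent $\mathrm{Ber}(p)$ entries with fixed $p\le1/2$, the sharp rate $(1-p+o(1))^{nk}$ was proved by Tikhomirov [Ti] for $k=1$, by Jain, Sah and Sawhney [JSS2] for fixed $k$, and by Song and Wang [SW] for $k=o(\sqrt{\log n})$. Hu, Song and Wu [HSW] found the full asymptotic for $k=1$, $p=1/2$. A bound $e^{-cnk}$ for all $k$ is due to Hunter, Kwan, Sauermann and Sawhney [HKSS] for random signs, and to Polavarapu [Po] for general independent entries. The rate $(1/2+o(1))^{nk}$ for all $k$ is conjectured in [HKSS, §1.1].

### New results

**Theorem 1.1.** Let $0<\varepsilon<1$, $n\ge n_0(\lambda,\varepsilon)$, $\lambda n\le d\le(1-\lambda)n$ and $1\le k\le n$. If $A$ is uniform on $\mathcal M_{n,d}$, then
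$$\mathbb P[\operatorname{rank}A\le n-k]\le\binom nd^{-(1-\varepsilon)k}.$$
If this probability is nonzero, it is at least $\binom nd^{-(1+\varepsilon)k}$. It is nonzero whenever $k\le(1-\varepsilon)n$.

**Theorem 1.2.** Fix $0<p\le1/2$. If $A$ is an $n\times n$ matrix with independent $\mathrm{Ber}(p)$ entries, then, uniformly for $1\le k\le n$,
$$\mathbb P[\operatorname{rank}A\le n-k]=(1-p+o(1))^{nk}.$$
For independent uniform $\pm1$ entries, the probability is $(1/2+o(1))^{nk}$, uniformly for $1\le k<n$.

When $k$ is of order $n$, both upper bounds follow from a deterministic statement.

**Theorem 1.3.** Let $\varepsilon>0$, $n\ge n_0(\varepsilon)$ and $0\le r\le n$. The $n\times n$ zero-one matrices of rank at most $r$ can be partitioned into at most $e^{\varepsilon n^2}$ classes with the following property. Each class has sets $R,C\subseteq[n]$ with $|R|+|C|\le r+\varepsilon n$ such that a matrix in the class is determined by its rows indexed by $R$ and its columns indexed by $C$.

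### Method and credit

For $k\le cn$ we reduce integer kernel vectors modulo powers of two. We refine the reduction until it takes values in a group of exponential size, and then compute a first moment. This is a 2-adic version of Tikhomirov's threshold argument and inversion of randomness [Ti]. High moments are used for inversion of randomness over $\mathbb R$ in [HSW]. Counting kernel vectors over finite groups is familiar from Wood [Wo] and, for regular graphs, from Huang [Hu] and Mészáros [Mé]. The quantity $D_I$ below plays the role of Tran's combinatorial least common denominator [Tr].

For $k\ge cn$ we use the canonical filtration of a lattice, due to Stuhler and Grayson (see [Gr]), and the reverse Minkowski theorem [RS]. We do not use any earlier singularity or corank bound.

## 2. Preliminaries

We treat two models together.

* **(Reg)** $A$ is uniform on $\mathcal M_{n,d}$ and $p=d/n$. Put $H=-p\log p-(1-p)\log(1-p)$ and $\iota=1$. Let $\Omega$ be the *slice* of vectors in $\{0,1\}^n$ with $d$ ones.
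* **(Ber)** $A$ has independent $\mathrm{Ber}(p)$ entries, with $\lambda\le p\le1/2$. Put $H=-\log(1-p)$, $\iota=0$ and $\Omega=\{0,1\}^n$.

Let $\mu$ denote the product $\mathrm{Ber}(p)$ measure on any set of coordinates, and put $\sigma^2=p(1-p)\ge\lambda/2$. In both models $\lambda\le H\le\log2$, and $\mu(x)\le e^{-Hn}$ for $x\in\Omega$. In (Reg), $\binom nd=e^{Hn+O(\log n)}$. The upper bounds to be proved therefore read
$$\mathbb P[\operatorname{rank}A\le n-k]\le e^{-(H-o(1))nk}.\tag{2.1}$$
Throughout, $n$ is large in terms of all fixed constants, and estimates are uniform in $p$.

### Distance from the constant vectors

Let $\mathbb T=\mathbb R/\mathbb Z$, $\mathbf e(t)=e^{2\pi it}$ and $\phi(t)=1-p+p\,\mathbf e(t)$. For $I\subseteq[n]$ and $\theta\in\mathbb T^n$, put
$$D_I(\theta)=\min_{\alpha\in\mathbb T}\sum_{j\in I}\bigl(1-\cos2\pi(\theta_j+\alpha)\bigr)=|I|-\Bigl|\sum_{j\in I}\mathbf e(\theta_j)\Bigr|.$$
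This is unchanged when a constant vector is added to $\theta$. Since $1-\cos2\pi t=\frac12|\mathbf e(t)-1|^2$,
$$\sqrt{D_I(\theta-\theta')}\le\sqrt{D_I(\theta)}+\sqrt{D_I(\theta')}.\tag{2.2}$$
Since $|\phi(t)|^2=1-2\sigma^2(1-\cos2\pi t)$,
$$|\phi(t)|\le e^{-\sigma^2(1-\cos2\pi t)},\qquad\prod_{j\in I}|\phi(\theta_j)|\le e^{-\sigma^2D_I(\theta)}.\tag{2.3}$$

Let $\mathbb T_Q=Q^{-1}\mathbb Z/\mathbb Z$. If $\theta\in\mathbb T_Q^n$ differs from every constant vector in at least $t$ coordinates of $I$, then
$$D_I(\theta)\ge2t/Q^2.\tag{2.4}$$
Indeed, at most one point of $\mathbb T_Q$ is at distance less than $1/(2Q)$ from $-\alpha$, and $1-\cos2\pi x\ge8x^2$ for $|x|\le1/2$.

### The regularity constraints

We use the following special case of the theorem of Canfield, Greenhill and McKay [CGM, Theorem 1]. Let $0\le\ell\le\sqrt n\log^3n$ and $n'=n-\ell$. Let $t_1,\dots,t_n$ be integers with sum $n'd$ and $|t_j-pn'|\le\ell$. The number of $n'\times n$ zero-one matrices with row sums $d$ and column sums $t_j$ is
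$$\binom nd^{n'}\binom{n'n}{n'd}^{-1}\prod_j\binom{n'}{t_j}\,e^{O(1+\ell^2/n)}=\binom nd^{n'}(2\pi\sigma^2n)^{-n/2}e^{O(\ell^2+\log n)}.\tag{2.5}$$
The second form follows from Stirling's formula. In particular,
$$P_0:=|\mathcal M_{n,d}|\binom nd^{-n}=(2\pi\sigma^2n)^{-n/2}e^{O(\log n)}.\tag{2.6}$$
The model (Reg) arises from $n$ independent uniform vectors on the slice, used as rows or as columns, by conditioning their sum to be $d\mathbf 1$. This event has probability $P_0$.

Let $X$ be uniform on the slice, and put
$$\psi(\theta)=\mathbb E\,\mathbf e(\theta\cdot X),\qquad q=\mathbb P[\mathrm{Bin}(n,p)=d]=(1+o(1))(2\pi\sigma^2n)^{-1/2}.$$

**Lemma 2.1.** For $0\le u\le n/2$, we have $\int_{\mathbb T^n}|\psi|^{n-u}\le e^{u+o(n)}P_0$. Consequently, a sum of $n-u$ independent copies of $X$ takes each value with probability at most $e^{u+o(n)}P_0$.

*Proof.* Write $D=D_{[n]}(\theta)$ and $b(a)=\int_{\mathbb T}e^{-a(1-\cos2\pi t)}dt$. The function $b$ is decreasing, $b(0)=1$, and $b(a)\sim(2\pi a)^{-1/2}$ as $a\to\infty$. For $a>0$,
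$$\int_{\mathbb T}\exp\Bigl(-a\sum_j\bigl(1-\cos2\pi(\theta_j+\alpha)\bigr)\Bigr)d\alpha=e^{-aD}\,b(a(n-D)).\tag{2.7}$$
Since $\psi(\theta)=q^{-1}\int\mathbf e(-d\alpha)\prod_j\phi(\theta_j+\alpha)\,d\alpha$, we obtain
$$|\psi(\theta)|\le q^{-1}b(\sigma^2(n-D))\,e^{-\sigma^2D}.$$
The factor before the exponential is $1+o(1)$ if $D\le\sqrt n$. Otherwise it is at most $q^{-1}\le\exp(n^{-1/4}D)$. Hence $|\psi|^{n-u}\le e^{o(n)}e^{-aD}$ with $a=(\sigma^2-n^{-1/4})(n-u)$. Integrating (2.7) over $\theta$ gives
$$\int e^{-aD}d\theta\le\frac{b(a)^n}{b(an)}=e^{o(n)}\bigl(2\pi\sigma^2(n-u)\bigr)^{-n/2}.$$
Now use (2.6) and $(1-u/n)^{-n/2}\le e^u$. The last assertion follows by Fourier inversion. ∎

## 3. Inversion of randomness in finite 2-groups

**Lemma 3.1.** Let $G$ be a finite abelian 2-group, $J$ a finite set, and $v$ uniform on $G^J$. Let $f:G\to[0,\infty)$ have average at most $a$. Let $w:\{0,1\}^J\to[0,\tau]$ have sum at most $1$. For every $y\in G$ and every integer $r\ge1$,
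$$\mathbb E\Bigl(\sum_xw(x)f(y-x\cdot v)\Bigr)^r\le\bigl(a+2^r\tau\|f\|_\infty\bigr)^r.$$

*Proof.* Expand the power as a sum over $x_1,\dots,x_r$. Call $x_i$ *new* if it lies outside the $\mathbb F_2$-span of $x_1,\dots,x_{i-1}$. The matrix of new vectors has an odd maximal minor. As $G$ is a 2-group, the corresponding elements $x_i\cdot v$ are independent and uniform on $G$.

Thus $\mathbb E\prod_if(y-x_i\cdot v)$ is at most a product with a factor $a$ for each new vector and a factor $\|f\|_\infty$ for each other vector. Given $x_1,\dots,x_{i-1}$, the vectors that are not new have total weight at most $2^r\tau$. Sum over $x_r,x_{r-1},\dots,x_1$ in turn. ∎

In Sections 3 and 4, fix $0<\varepsilon<\lambda/10$, and fix $0<\beta<1/4$ with $\lambda^{-3\beta}\le e^{\varepsilon/2}$. A *block* is a subset of $[n]$ of size $\lceil\beta n\rceil$.

Let $m\ge1$, and let $G$ be a quotient of $\mathbb Z^m$ whose order is a power of two. Characters are homomorphisms $\chi:G\to\mathbb T$, and they act on $v\in G^n$ coordinatewise. Let $\mathcal K(v)$ be the event that $Av$ is a constant vector in (Reg), and the event that $Av=0$ in (Ber). We call $v$

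* **good** if $\mathbb P[\mathcal K(v)]\le e^{\varepsilon nm}|G|^{\iota-n}$;
* **$(I,\eta)$-spread** if $D_I(\chi(v))\ge\eta n$ for every character $\chi\ne0$.

Both are deterministic properties of $v$.

**Proposition 3.2.** For every $\eta>0$ there is $c_1=c_1(\lambda,\varepsilon,\beta,\eta)>0$ such that the following holds for large $n$, uniformly in $m$ and $G$. If $|G|\le e^{(H-\varepsilon)n}$ and $I$ is a block, then at most $e^{-c_1n^2}|G|^n$ vectors in $G^n$ are $(I,\eta)$-spread but not good.

*Proof.* Put
$$\gamma=\min\{\varepsilon/2,\ \lambda\eta/16,\ \lambda\beta/4\},\qquad r=\lceil\gamma n\rceil,\qquad M=e^{\gamma^2n/4}.$$
Choose a block $J$ disjoint from $I$, and let $L=[n]\setminus(I\cup J)$. Spreadness depends only on $v_I$. Fix a spread $v_I$, and choose $v_L$ and $v_J$ uniformly at random. Let
$$\mathcal X=\{x\in\{0,1\}^L:\mu(x)\le e^{-(H-\varepsilon/2)n}\}.$$
Every $x\in\Omega$ has $x_L\in\mathcal X$, because $\mu(x_L)\le e^{-Hn}\lambda^{-2|I|}$.

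For $L\subseteq K\subseteq[n]$, $\theta\in\mathbb T^n$ and $y\in G$, define
$$\Phi_K(\theta)=\sum_x\mu(x)\mathbf e(\theta_K\cdot x),\qquad f^K_\theta(y)=|G|\sum_x\mu(x)\mathbf e(\theta_K\cdot x)\,1[x\cdot v_K=y].$$
Both sums run over $x\in\{0,1\}^K$ with $x_L\in\mathcal X$. Then
$$f^K_\theta(y)=\sum_\chi\Phi_K(\theta+\chi(v))\,\mathbf e(-\chi(y)).\tag{3.1}$$
Adding a coordinate $j$ to $K$ replaces $f^K_\theta(y)$ by
$$(1-p)f^K_\theta(y)+p\,\mathbf e(\theta_j)f^K_\theta(y-v_j).$$
This does not increase the supremum norm, and it multiplies the $\chi$-term of (3.1) by $\phi(\theta_j+\chi(v_j))$.

*Step 1: the coordinates in $L$ give a weak uniform bound.* Apply Lemma 3.1 with $f=|G|1_{\{0\}}$ and $w=\mu1_{\mathcal X}$. Here $a=1$ and $2^r\tau\|f\|_\infty\le2^re^{-\varepsilon n/2}\le1$. So $\mathbb E f^L_0(y)^r\le2^r$. Also $|f^L_\theta|\le f^L_0$. Except with probability $|G|(2/M)^r\le e^{-\gamma^3n^2/5}$, we therefore have
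$$\|f^L_\theta\|_\infty\le M\quad\text{for all }\theta.$$
Fix such a $v_L$.

*Step 2: the coordinates in $I$ damp all characters but one.* Let $\chi_\theta$ minimize $D_I(\theta+\chi(v))$, with ties broken by a fixed order. It depends on $v$ only through $v_I$, and $\chi_{\theta+\alpha\mathbf 1}=\chi_\theta$. By spreadness and (2.2), every $\chi\ne\chi_\theta$ satisfies $D_I(\theta+\chi(v))\ge\eta n/4$.

Let $g_\theta$ be $f^{L\cup I}_\theta$ with its $\chi_\theta$-term removed. That term has modulus at most $1$. By Parseval's identity and (2.3),
$$\|g_\theta\|_\infty\le2M,\qquad\Bigl(\frac1{|G|}\sum_y|g_\theta(y)|^2\Bigr)^{1/2}\le Me^{-\sigma^2\eta n/4}\le e^{-\gamma n}.$$

*Step 3: the coordinates in $J$ make the error small at every $y$.* Let $E_\theta$ be $f^{[n]}_\theta$ with its $\chi_\theta$-term removed. Then
$$E_\theta(y)=\sum_{x\in\{0,1\}^J}\mu(x)\mathbf e(\theta_J\cdot x)\,g_\theta(y-x\cdot v_J),$$
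and $g_\theta$ does not depend on $v_J$. Apply Lemma 3.1 to $|g_\theta|$, with $a=e^{-\gamma n}$ and $\tau=(1-\lambda)^{|J|}\le e^{-4\gamma n}$. This gives $\mathbb E|E_\theta(y)|^r\le(2e^{-\gamma n})^r$. Since $|E_\theta|\le2M$,
$$\mathbb E|E_\theta(y)|^n\le(2M)^n(2e^{-\gamma n})^r\le4^ne^{-3\gamma^2n^2/4}.$$
Let $\nu$ be Haar measure on $\mathbb T^n$ in (Reg), and the point mass at $0$ in (Ber). Integrate against $\nu$, sum over $y$, and apply Markov's inequality. Except with probability $e^{-\gamma^2n^2/4}$,
$$\Bigl(\int|E_\theta(y)|^nd\nu(\theta)\Bigr)^{1/n}\le e^{-\gamma^2n/4}\quad\text{for all }y\in G.\tag{3.2}$$

*Step 4: (3.2) implies that $v$ is good.* In (Ber),
$$\mathbb P[Av=0]=|G|^{-n}f_0^{[n]}(0)^n\le|G|^{-n}(1+e^{-\gamma^2n/4})^n\le2|G|^{-n}.$$
In (Reg), with $X$ uniform on the slice, put
$$F_y(\theta)=|G|\,\mathbb E\bigl[\mathbf e(\theta\cdot X)1[X\cdot v=y]\bigr]=q^{-1}\int_{\mathbb T}\mathbf e(-d\alpha)f^{[n]}_{\theta+\alpha\mathbf 1}(y)\,d\alpha.$$
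Since $\chi_{\theta+\alpha\mathbf 1}=\chi_\theta$,
$$F_y(\theta)=\psi(\theta+\chi_\theta(v))\,\mathbf e(-\chi_\theta(y))+q^{-1}\int_{\mathbb T}\mathbf e(-d\alpha)E_{\theta+\alpha\mathbf 1}(y)\,d\alpha.$$
Bound $|\psi(\theta+\chi_\theta(v))|^n$ by $\sum_\chi|\psi(\theta+\chi(v))|^n$. Minkowski's inequality, Lemma 2.1 and (3.2) then give
$$\|F_y\|_{L^n(\mathbb T^n)}\le\Bigl(|G|\int|\psi|^n\Bigr)^{1/n}+q^{-1}e^{-\gamma^2n/4}\le(1+o(1))(|G|P_0)^{1/n}.$$
Here we used that $P_0^{1/n}$ has order $n^{-1/2}$. Fourier inversion for the column sums yields
$$\mathbb P[Av=y\mathbf 1]\le P_0^{-1}|G|^{-n}\int|F_y|^n\le e^{o(n)}|G|^{1-n}.$$
Finally, $Av=y\mathbf 1$ forces $ny=d\sum_jv_j$. This equation has at most $|G/nG|\le n^m$ solutions $y$, so $v$ is good.

The proposition follows with $c_1=\gamma^3/6$. ∎

## 4. Small corank

**Proposition 4.1.** There is $c=c(\lambda,\varepsilon)>0$ such that, in both models, for large $n$ and $1\le k\le cn$,
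$$\mathbb P[\operatorname{rank}A\le n-k]\le e^{-(H-7\varepsilon)nk}.$$

Call a word in $\mathbb F_2^n$ *almost constant* if it is within Hamming distance $\delta n$ of $0$ or $\mathbf 1$. We choose constants in the following order.

1. Choose $0<\delta\le\varepsilon$ so that there are at most $\frac12e^{\varepsilon n}$ almost constant words, and so that $1+\log(x+1)\le\varepsilon x$ for all $x\ge1/(2\delta)$.
2. Choose a power of two $Q\ge4$ so that, for large $n$,
$$\rho:=Q(4/Q)^{\beta n/2}\le(200e^{1/\varepsilon})^{-n}.$$
3. Put $\eta=\delta\beta/Q^2$, and take $c_1$ from Proposition 3.2.
4. Take $c>0$ sufficiently small in terms of all these constants.

For $1\le k\le cn$, put
$$m=\lceil\varepsilon k\rceil\le k,\qquad k'=k-m+1\ge(1-\varepsilon)k,\qquad S=\Bigl\lfloor\frac{(H-\varepsilon)n}{\log2}\Bigr\rfloor\le n.$$

### Almost constant words

In (Ber), let $\mathcal B_1$ be the event that there are $k'$ linearly independent almost constant words $w_i$ with $Aw_i=0$ over $\mathbb F_2$. In (Reg), let $\mathcal B_1$ be the event that there are $k'$ linearly independent words $w_i$ of weight at most $\delta n$ with $Aw_i\in\{0,\mathbf 1\}$ over $\mathbb F_2$.

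**Lemma 4.2.** $\mathbb P[\mathcal B_1]\le e^{-(H-3\varepsilon)nk'}$.

*Proof.* There are at most $e^{\varepsilon nk'}$ choices of the words $w_i$ and the values $Aw_i$. Fix one, and let $T$ be the union of the supports of the words. By linear independence, there is $J\subseteq T$ of size $k'$ such that the equations determine the columns of $A$ in $J$ from those in $T\setminus J$. In (Ber), the equations therefore hold with probability at most $e^{-Hnk'}$.

In (Reg), sample the columns independently from the slice. We bound the probability that the equations hold and the columns sum to $d\mathbf 1$.

If $k'\le1/(2\delta)$, then $|T|\le\delta nk'\le n/2$. Expose the columns in $T\setminus J$, then those in $J$, then the rest. By Lemma 2.1, the probability is at most
$$\binom nd^{-k'}e^{\delta nk'+o(n)}P_0.$$

If $k'>1/(2\delta)$, first expose all columns outside $J$. Their sum must lie in $\{d-k',\dots,d\}^n$. By Lemma 2.1, the probability is at most
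$$(k'+1)^ne^{k'+o(n)}P_0\binom nd^{-k'}.$$

After division by $P_0$, both bounds are at most $e^{-(H-2\varepsilon)nk'}$. A union bound completes the proof. ∎

### Refining the quotient

For a sublattice $N\subseteq\mathbb Z^m$ whose index is a power of two, write $G_N=\mathbb Z^m/N$. The lattice $N$ has $2^m-1\le4^{m-1}$ sublattices of index two, and each contains $2N$. Every sublattice of index $2^s$ is reached from $\mathbb Z^m$ by $s$ such steps. Hence
$$\#\{N:[\mathbb Z^m:N]=2^s\}\le4^{s(m-1)}.\tag{4.1}$$

Let $I$ be a block, and let $N\subseteq Q\mathbb Z^m$ satisfy $[\mathbb Z^m:N]=2^s$ with $s<S$. Call $v'\in G_{2N}^n$ *terminal* for $(I,N)$ if:

* its image $v$ in $G_N^n$ is $(I,\eta)$-spread and good;
* for no $N'\subset N$ of index two is its image in $G_{N'}^n$ both $(I,\eta)$-spread and good.

Let $\mathcal B_2$ be the event that $\mathcal K(v)$ holds for the image $v$ of some terminal vector, for some $(I,N)$.

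**Lemma 4.3.** $\mathbb P[\mathcal B_2]\le2e^{-nk}$.

*Proof.* Fix $(I,N)$, and let $v'$ be uniform on $G_{2N}^n$. We first bound the probability that $v'$ is terminal. By Proposition 3.2, the probability that its image in some $G_{N'}^n$ is spread but not good is at most $2^me^{-c_1n^2}$.

Suppose instead that $v$ is spread and none of the images in the groups $G_{N'}^n$ is spread. Fix a basis $b_1,\dots,b_m$ of $N$, and let $N_i$ be the lattice obtained by doubling $b_i$. For each $i$ there is a nonzero character $\chi_i$ of $G_{N_i}$ with
$$D_I(\chi_i(v'))<\eta n.\tag{4.2}$$
Since $v$ is spread, $\chi_i$ does not vanish on $N$. Thus $\chi_i(b_i)=1/2$, and $\chi_i(b_j)=0$ for $j\ne i$.

There are at most $2^{nm}$ tuples of characters with these values. Fix one. Each $b_j/Q$ belongs to $\mathbb Z^m$, and $\chi_i(b_j/Q)=a_{ij}/(2Q)$ for an integer matrix $(a_{ij})$ congruent to the identity modulo $2$. This matrix is invertible modulo $2Q$. So the image of $(\chi_1,\dots,\chi_m):\mathbb Z^m\to\mathbb T^m$ contains $\mathbb T_Q^m$.

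It follows that the joint law of $\chi_1(v'),\dots,\chi_m(v')$ is unchanged when we add independent uniform vectors $U_1,\dots,U_m\in\mathbb T_Q^n$. Hence the probability that (4.2) holds for all $i$ is at most
$$\Bigl(\sup_\theta\mathbb P[D_I(\theta+U_1)<\eta n]\Bigr)^m.$$
If $u,u'\in\mathbb T_Q^n$ both satisfy the inequality inside, then $D_I(u-u')<4\eta n$ by (2.2). By (2.4), $u-u'$ is constant on $I$ apart from at most $2\delta\beta n\le|I|/2$ coordinates. The supremum is therefore at most $Q\,2^{|I|}Q^{-|I|/2}\le\rho$.

So the proportion of terminal vectors is at most $2^{nm}(e^{-c_1n^2}+\rho^m)$. There are $2^{nm}|G_N|^n$ vectors $v'$ in all. For a terminal one, goodness gives
$$\mathbb P[\mathcal K(v)]\le e^{nm}2^n|G_N|^{-n}.$$
There are at most $2^n$ blocks and, by (4.1), at most $4^{nm}$ lattices $N$. Multiplying these bounds gives
$$\mathbb P[\mathcal B_2]\le200^{nm}(e^{-c_1n^2}+\rho^m).$$
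The first term is at most $e^{-nk}$ because $m\le k\le cn$. The second is at most $e^{-nm/\varepsilon}\le e^{-nk}$. ∎

### Proof of Proposition 4.1

Let $Y=Y(A)$ count the pairs $(N,v)$ for which $[\mathbb Z^m:N]=2^S$, the vector $v\in G_N^n$ is good, and $\mathcal K(v)$ holds. By (4.1) and the definition of goodness,
$$\mathbb EY\le4^{S(m-1)}e^{\varepsilon nm}2^{S\iota}.\tag{4.3}$$
Fix $A$ of corank at least $k$ outside $\mathcal B_1\cup\mathcal B_2$. We show that
$$Y\ge2^{(S-m)(k+\iota)}.\tag{4.4}$$

Choose a rational $k$-dimensional subspace of $\ker A$. In (Reg), add $\mathbb R\mathbf 1$ to it; this increases the dimension because $A\mathbf 1=d\mathbf 1$. Let $\Lambda$ be the lattice of all integer points in the resulting space. A basis matrix $B$ of $\Lambda$ has size $n\times(k+\iota)$ and has an integer left inverse. In particular, the reduction $\mathcal C\subseteq\mathbb F_2^n$ of $\Lambda$ has dimension $k+\iota$.

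Let $\mathcal C_0$ be the span of the almost constant words in $\mathcal C$. In (Reg) we have $\mathbf 1\in\mathcal C$, so $\mathcal C_0$ is spanned by $\mathbf 1$ and words of weight at most $\delta n$. In both models, the failure of $\mathcal B_1$ gives
$$\dim\mathcal C_0\le k'-1+\iota=\dim\mathcal C-m.$$
Choose an $n\times m$ matrix $V_0$ with columns in $\Lambda$ whose reductions are independent modulo $\mathcal C_0$. Each nonzero $\mathbb F_2$-combination of these columns has at least $\delta n$ zeros and at least $\delta n$ ones.

There is a block $I$ on which each such combination has at least $\delta\beta n/2$ zeros and at least $\delta\beta n/2$ ones. Indeed, by the hypergeometric Chernoff bound, a random block fails with probability at most $2^{m+1}e^{-\delta\beta n/8}<1$.

Let $V\equiv V_0\pmod2$ be any matrix with columns in $\Lambda$. Write $V_N\in G_N^n$ for the list of its rows modulo $N$. The event $\mathcal K(V_N)$ holds for every $N$.

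**Claim.** $V_N$ is good for some $N$ of index $2^S$.

Start with $N=Q\mathbb Z^m$, whose index is at most $2^S$ because $c$ is small. Every nonzero character $\chi$ of $G_N$ has a multiple of order two. So some multiple of $\chi(V_N)$ equals $\frac12Va$ modulo $1$, for an integer vector $a\not\equiv0\pmod 2$. Hence $\chi(V_N)$ differs from every constant vector in at least $\delta\beta n/2$ coordinates of $I$. By (2.4), $V_N$ is $(I,\eta)$-spread. It is also good, because Proposition 3.2 allows at most $e^{-c_1n^2}Q^{mn}<1$ exceptions.

Now take $N\subseteq Q\mathbb Z^m$ of largest index $2^s\le2^S$ such that $V_N$ is spread and good. If $s<S$, then $V_{2N}$ is terminal and $\mathcal B_2$ holds. This proves the claim.

Finally, let $V=BZ$, where $Z$ is a uniformly random $(k+\iota)\times m$ matrix with entries in $\{0,\dots,2^S-1\}$. With probability $2^{-(k+\iota)m}$ we have $V\equiv V_0\pmod2$. In that case, some pair $(N,V_N)$ is counted by $Y$.

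For fixed $N$ of index $2^S$, the rows of $Z$ are independent and uniform modulo $N$. Since $B$ has an integer left inverse, $V_N$ takes each value with probability at most $2^{-S(k+\iota)}$. Thus $2^{-(k+\iota)m}\le Y\,2^{-S(k+\iota)}$, which is (4.4).

By Markov's inequality and (4.3), the probability of (4.4) is at most
$$4^{S(m-1)}e^{\varepsilon nm}2^{2km}2^{-Sk}\le e^{-(H-6\varepsilon)nk}.$$
Here we used $m-1\le\varepsilon k$ and $m\le k\le cn$. Adding the bounds of Lemmas 4.2 and 4.3 proves the proposition. ∎

## 5. Large corank

### Heights of subspaces

All subspaces in this section are rational subspaces of $\mathbb R^n$. Let $h(U)$ be the logarithm of the covolume of $U\cap\mathbb Z^n$ in $U$, with $h(0)=0$. The number $e^{2h(U)}$ is a positive integer.

For $U\subseteq W$, let $\Gamma(W/U)$ be the orthogonal projection of $W\cap\mathbb Z^n$ to $U^\perp$. This is a lattice of covolume $e^{h(W)-h(U)}$. Its primitive sublattices are the $\Gamma(U'/U)$ with $U\subseteq U'\subseteq W$. We have the standard inequality
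$$h(U+U')+h(U\cap U')\le h(U)+h(U').\tag{5.1}$$
It holds because $\Gamma(U'/(U\cap U'))$ projects orthogonally onto a finite-index sublattice of $\Gamma((U+U')/U)$. In particular, intersecting with a coordinate subspace does not increase $h$.

Call a lattice *$a$-sparse* if each of its sublattices of rank $j$ has covolume at least $a^j$, for every $j$. We use two known results.

* **Reverse Minkowski theorem** [RS, Theorem 1.2]. If $\Gamma$ is $1$-sparse of rank at most $n$ and $t=10(\log n+2)$, then $\sum_{x\in\Gamma}e^{-\pi t^2|x|^2}\le3/2$. Consequently, the number of points of length at most $\ell$ in an $a$-sparse lattice of rank at most $n$ is at most
$$\tfrac32\exp\bigl(100\pi(\log n+2)^2\ell^2/a^2\bigr).\tag{5.2}$$
* **Transference** [Ba]. The successive minima of a lattice $\Gamma$ of rank $u$ and its dual satisfy $\lambda_u(\Gamma)\lambda_1(\Gamma^*)\le u$. We also use the elementary fact that $\Gamma$ has a basis of vectors of length at most $u\lambda_u(\Gamma)$.

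For $\kappa>0$, consider the subspaces $U\subseteq W$ that minimize $h(U)-\kappa\dim U$. By (5.1) they are closed under sums, so there is a largest one. Denote it by $W_\kappa$. It has the following properties.

* **(P1)** $h(W_\kappa)\le\kappa\dim W_\kappa$.
* **(P2)** $\Gamma(W/W_\kappa)$ is $e^\kappa$-sparse.
* **(P3)** The dual of $W_\kappa\cap\mathbb Z^n$ is $e^{-\kappa}$-sparse.
* **(P4)** If $W\subseteq W'$, then $W_\kappa\subseteq W'_\kappa$.

The first three follow by comparing $W_\kappa$ with $0$, with larger subspaces, and with smaller subspaces. For (P3), note that the primitive sublattices of the dual are the duals of the lattices $\Gamma(W_\kappa/U)$. For (P4), inequality (5.1) and the minimality of $W_\kappa$ show that $W_\kappa+W'_\kappa$ is a minimizer inside $W'$.

### Approximating subspaces of small height

Put
$$h_0=2n\log\log n,\qquad\kappa=\tfrac1{10}\log n,\qquad s=h_0/\kappa.$$
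Then $s=o(n)$ and $s^2\log n=o(n^2)$.

**Lemma 5.1.** There is a family $\mathcal F$ of $e^{o(n^2)}$ subspaces such that, for every $W$ with $h(W)\le h_0$, some $F\in\mathcal F$ satisfies
$$\dim(F\cap W)\ge\dim W-s,\qquad\dim(F+W)\le\dim W+s.$$

*Proof.* We construct $F$ from $W$ and then count the possible results.

*Construction.* Choose a set $P$ of $\dim W$ coordinates onto which $W$ projects isomorphically. For $J\subseteq P$, let $W^J$ consist of the vectors in $W$ that vanish on $P\setminus J$. Then $\dim W^J=|J|$ and $h(W^J)\le h_0$. Put $U_J=(W^J)_\kappa$ and
$$\Delta(J)=h(U_J)+\kappa(|J|-\dim U_J)=\min_{U\subseteq W^J}\bigl(h(U)+\kappa\operatorname{codim}_{W^J}U\bigr).$$
We have $0\le\Delta(J)\le h_0$. The spaces $U_J$ increase with $J$, by (P4). So does $\Delta$: if $J\subseteq J'$, then $U_{J'}\cap W^J$ has height at most $h(U_{J'})$, and its codimension in $W^J$ is at most that of $U_{J'}$ in $W^{J'}$.

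Start with $J=\emptyset$. While some $j\in P\setminus J$ has $\dim U_{J\cup\{j\}}-\dim U_J\ne1$, add it to $J$. A step with increment $0$ raises $\Delta$ by $\kappa$, so there are at most $s$ such steps. Since $\dim U_J\le|J|$, the steps with increment at least $2$ are no more numerous. At the end, writing $U=U_J$, we have
$$|J|\le2s,\qquad\dim U\ge|J|-s,\qquad h(U)\le h_0.$$

For every $j\in P\setminus J$, the lattice $\Gamma(U_{J\cup\{j\}}/U)$ has rank one. Its covolume is at most $e^\kappa$, by minimality of $U_{J\cup\{j\}}$. So there is $z_j\in\mathbb Z^n$ with
$$U_{J\cup\{j\}}=U+\mathbb Rz_j,\qquad\operatorname{dist}(z_j,U)\le e^\kappa.$$
Moreover $z_j\notin W^J$, since otherwise $U_{J\cup\{j\}}$ would be a minimizer inside $W^J$ larger than $U$. Thus $j$ is the only coordinate in $P\setminus J$ at which $z_j$ is nonzero. It follows that $W'=U+\operatorname{span}(z_j:j\in P\setminus J)$ is a subspace of $W$ of dimension at least $\dim W-s$.

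Let $U^+$ minimize $h+\kappa\dim$ among all subspaces containing $U$, and choose it as a function of $U$ alone. Comparison with $U$ gives $\dim U^+\le\dim U+s$. Comparison with larger subspaces shows that $\Gamma(\mathbb R^n/U^+)$ is $e^{-\kappa}$-sparse. The space $F=U^++W'$ satisfies both required inequalities.

*Counting the spaces $U$.* The lattice $\Gamma=U\cap\mathbb Z^n$ has rank $u\le2s$, and its dual is $e^{-\kappa}$-sparse by (P3). Assume $u\ge1$. By transference, $\Gamma$ has a basis of vectors of length at most $u^2e^\kappa\le n^3$. Let $B$ be the corresponding $n\times u$ matrix. There are $n^{O(s^2)}=e^{o(n^2)}$ choices of $u$ and the integer Gram matrix $\Sigma=B^{\mathsf T}B$.

Fix $\Sigma$. Each row $b$ of $B$ lies in $\mathbb Z^u$ and satisfies $b\Sigma^{-1}b^{\mathsf T}\le1$, because $B\Sigma^{-1}B^{\mathsf T}$ is an orthogonal projection. The lattice $\mathbb Z^u$ with the quadratic form $\Sigma^{-1}$ is isometric to $\Gamma^*$. By (5.2), each of the $n$ rows has at most $\exp(O(n^{1/5}\log^2n))$ possible values. Hence there are $e^{o(n^2)}$ possible spaces $U$.

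*Counting the spaces $F$.* Given $U$, the space $F$ is determined by the projections of the $z_j$ to $(U^+)^\perp$. These are at most $n$ points of length at most $e^\kappa$ in $\Gamma(\mathbb R^n/U^+)$. By (5.2), each has at most $\exp(O(n^{2/5}\log^2n))$ possible values. The total count is $e^{o(n^2)}$. ∎

### Proof of Theorem 1.3

For a subspace $V$, write $V^\circ=V_{\kappa_0}$ with $\kappa_0=2\log\log n$. By (P1), $h(V^\circ)\le h_0$. By (P2), $\Gamma(V/V^\circ)$ is $(\log^2n)$-sparse. Applying (5.2) with $\ell=\sqrt n$ shows that
$$V\cap\{0,1\}^n\text{ meets at most }\exp(O(n/\log^2n))\text{ cosets of }V^\circ.\tag{5.3}$$
Number these cosets in the order of their lexicographically first zero-one points.

Put $T=\lceil2/\varepsilon\rceil$. Let $A$ have rank at most $r$, and let $V_0$ be its row space. Define $V_{i+1}=V_i+F_i$, where $F_i\in\mathcal F$ is given by Lemma 5.1 for $W=V_i^\circ$. Then
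$$\dim V_{i+1}\le\dim V_i+s,\qquad\dim F_i\ge\dim V_i^\circ-s.$$
Since all dimensions lie between $0$ and $n$, some $0\le i<T$ satisfies $\dim V_{i+1}^\circ\le\dim V_i^\circ+n/T$. Put $V=V_{i+1}$ and $E=F_0+\dots+F_i$.

Since $V=V_0+E$, there is a set $R$ of $\dim V-\dim E$ rows of $A$ which, together with $E$, span $V$. Choose a set $C$ of $\dim V^\circ$ coordinates onto which $V^\circ$ projects isomorphically. Then
$$|R|+|C|\le(r+Ts)-(\dim V_i^\circ-s)+(\dim V_i^\circ+n/T)\le r+\varepsilon n.$$

Label $A$ by $(F_0,\dots,F_i)$, by $R$ and $C$, and by the list of the numbers of the cosets of $V^\circ$ that contain its rows. By Lemma 5.1 and (5.3), there are $e^{o(n^2)}$ labels. The classes are the sets of matrices with a given label.

The label and the rows in $R$ determine $V$. They therefore determine $V^\circ$ and the coset of every row. A vector in a known coset of $V^\circ$ is determined by its coordinates in $C$. So the label, the rows in $R$ and the columns in $C$ determine $A$. ∎

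### Proof of the upper bound (2.1)

Proposition 4.1 covers $k\le cn$. For $k\ge cn$, apply Theorem 1.3 with $r=n-k$ and with $c\varepsilon$ in place of $\varepsilon$. There are at most $e^{\varepsilon nk}$ classes, and each has $|R|+|C|\le n-(1-\varepsilon)k$.

In (Reg), every row and column has $\binom nd$ possible values. So a class has probability at most
$$\binom nd^{|R|+|C|}\Big/|\mathcal M_{n,d}|\le P_0^{-1}\binom nd^{-(1-\varepsilon)k}.$$
In (Ber), expose the rows in $R$ and the columns in $C$. Membership in the class prescribes the remaining $(n-|R|)(n-|C|)\ge(1-\varepsilon)nk$ entries. So a class has probability at most $(1-p)^{(1-\varepsilon)nk}$.

Since $P_0^{-1}=e^{O(n\log n)}$, summing over the classes gives at most $e^{-(H-3\varepsilon)nk}$ in both models. As $\varepsilon$ is arbitrary, (2.1) holds uniformly for $1\le k\le n$. ∎

## 6. Lower bounds

**Proof of Theorem 1.2.** The upper bound is (2.1). The first $k$ rows vanish with probability $(1-p)^{nk}$, which gives the lower bound.

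For a sign matrix, multiply rows and columns by signs so that the first row and column consist of ones. Then subtract the first row from the others. The lower right $(n-1)\times(n-1)$ block has independent uniform entries in $\{0,-2\}$, and it has the same corank as the original matrix. Apply the case $p=1/2$. ∎

**Proof of Theorem 1.1.** The upper bound is (2.1). For the lower bound we consider three ranges.

*Range 1: $k\le\sqrt n\log^2n$.* Let the first $k+1$ rows all equal a vector $x$ in the slice. The remaining rows must have column sums $d-(k+1)x_j$. Apply (2.5) with $\ell=k+1$, sum over $x$, and use (2.6). This shows that the first $k+1$ rows are equal with probability
$$\binom nd^{-k}e^{O(k^2+\log n)}=\binom nd^{-(1+o(1))k}.$$

*Range 2: $\sqrt n\log^2n<k\le(1-\varepsilon/2)n$.* Put $t=\lceil\sqrt n\log n\rceil$, $n'=n-t$ and $u=n-k-2t\ge\varepsilon n/4$. Let $B$ be a $u\times n'$ matrix with independent $\mathrm{Ber}(p)$ entries. Repeat its rows cyclically to form an $n'\times n'$ matrix $B'$. Each row is used $O(1/\varepsilon)$ times. By Hoeffding's inequality, with probability $1-o(1)$:

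* the row sums $r_i$ and column sums $c_j$ of $B'$ are within $\lambda t$ of $pn'$;
* the sum $Z$ of all entries of $B'$ is within $\lambda t^2$ of $pn'^2$;
* the sum of all entries of $B$ is within $t^2$ of $pun'$.

By the third property, each such $B$ has probability at most $e^{-Hun'+O(t^2)}$. So there are at least $e^{Hn(n-k)-O(nt)}$ such matrices $B$.

Extend $B'$ to a real $n\times n$ matrix by placing in position $(i,j)$ the value
$$\frac{d-r_i}t\quad(i\le n'<j),\qquad\frac{d-c_j}t\quad(j\le n'<i),\qquad p+\frac{Z-pn'^2}{t^2}\quad(i,j>n').$$
These values lie in $[0,1]$, and every row and column now sums to $d$. By the integrality theorem for bipartite flows, the new entries can be replaced by zeros and ones without changing any row or column sum.

Thus each such $B$ gives a different matrix in $\mathcal M_{n,d}$ of rank at most $u+2t=n-k$. Since $|\mathcal M_{n,d}|\le e^{Hn^2}$ and $t=o(k)$, the probability is at least $e^{-(H+o(1))nk}$.

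*Range 3: $k>(1-\varepsilon/2)n$.* A nonempty event has probability at least
$$|\mathcal M_{n,d}|^{-1}\ge\binom nd^{-n}\ge\binom nd^{-(1+\varepsilon)k}.\qquad∎$$
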